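\documentclass[12pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{{\sc Lemma}}[section]
\newtheorem{proposition}[lemma]{{\sc Proposition}}
\newtheorem{theorem}[lemma]{{\sc Theorem}}
\newtheorem{remark}[lemma]{{\sc Remark}}
\numberwithin{equation}{section}

\def\Ga{{\mathfrak a}} \def\Gg{{\mathfrak g}} \def\Gk{{\mathfrak k}}
\def\Gl{{\mathfrak l}} \def\Gm{{\mathfrak m}} \def\Gp{{\mathfrak p}}
\def\Gt{{\mathfrak t}} \def\Gu{{\mathfrak u}}
\def\GA{{\mathfrak A}} \def\GZ{{\mathfrak Z}}
\def\BA{{\mathbb A}} \def\BC{{\mathbb C}} \def\BE{{\mathbb E}}
\def\BF{{\mathbb F}} \def\BQ{{\mathbb Q}} \def\BR{{\mathbb R}}
\def\BV{{\mathbb V}} \def\BZ{{\mathbb Z}}
\def\CB{{\mathcal B}} \def\CC{{\mathcal C}} \def\CE{{\mathcal E}}
\def\CF{{\mathcal F}} \def\CG{{\mathcal G}} \def\CK{{\mathcal K}}
\def\CL{{\mathcal L}} \def\CM{{\mathcal M}} \def\CN{{\mathcal N}}
\def\CO{{\mathcal O}} \def\CR{{\mathcal R}} \def\CS{{\mathcal S}}
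\def\CV{{\mathcal V}} \def\CX{{\mathcal X}} \def\CZ{{\mathcal Z}}
\def\sH{{\mathsf H}} \def\sT{{\mathsf T}} \def\sW{{\mathsf W}}
\def\St{{\mathrm{St}}} \def\op{{\mathrm{op}}} \def\aff{{\mathrm{aff}}}
\def\tS{{\tilde S}} \def\tA{{\tilde A}}
\DeclareMathOperator{\End}{End} \DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec} \DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\tr}{tr} \DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\gr}{gr} \DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Id}{Id} \DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\def\CEnd{\mathop{{\mathcal E}nd}\nolimits}

\begin{document}
\title[Quantum symmetric pairs at roots of unity]
{Non-restricted modules over quantum symmetric pairs at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U^\imath_\zeta$ be the De Concini--Kac form of the coideal subalgebra of a quantum symmetric pair. We assume that the order $\ell$ of $\zeta$ is odd, is at least the Coxeter number, and satisfies the usual coprimality conditions. We classify all irreducible $U^\imath_\zeta$-modules and express their dimensions through Lusztig's canonical bases for Springer fibers. This follows from a description of every block, regular or singular, over an arbitrary Frobenius central character. The block is Morita equivalent to a non-commutative Springer resolution, or to a singular variant of it, for the centralizer of a semisimple element in a possibly disconnected group. The proof uses the universal $K$-matrix in place of differential operators on a flag manifold.
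\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}
\subsection{}
Bezrukavnikov, Mirkovi\'c and Rumynin \cite{BMR}, \cite{BM} described the non-restricted modules over a semisimple Lie algebra in large characteristic by coherent sheaves near Springer fibers. Tanisaki \cite{T1} began the corresponding theory for the De Concini--Kac algebra $U_\zeta$ by proving the Azumaya property of differential operators on the quantized flag manifold. In \cite{T2} he reached Lusztig's multiplicity formula for regular blocks over unipotent classes, when the order $\ell$ of $\zeta$ is a prime power. Related results on quantum Harish-Chandra bimodules are due to Vu \cite{Vu}.

The algebra $U_\zeta$ is the member, for the trivial involution, of the family of Letzter's coideal subalgebras $U^\imath_\zeta$ attached to symmetric pairs \cite{Le}. The best known of the other members is the non-standard deformation $U'_\zeta(\mathfrak{so}_n)$. Families of its irreducible modules were constructed in \cite{IK} and \cite{We}, and the case $n=3$ was treated in \cite{HP}. For general pairs, Song and Zhang \cite{SZ} determined the center of $U^\imath_\zeta$, attached a twisted conjugacy class to each irreducible module, and computed the dimension of the module when this class has maximal dimension.

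In this paper we determine the irreducible modules and their dimensions over all classes, for all symmetric pairs of simple Lie algebras. The methods of \cite{T1} and \cite{T2} do not apply directly, because $U^\imath_\zeta$ has no natural triangular decomposition and no known flag manifold.

\subsection{}
Let $G$ be a simply-connected simple algebraic group over $\BC$, with Lie algebra $\Gg$, maximal torus $H$, weight lattice $\Lambda$, root lattice $Q$ and Coxeter number $h$. Throughout the paper $\zeta$ is a primitive $\ell$-th root of $1$, where
\begin{itemize}
\item[(a)] $\ell$ is odd and $\ell\geqq h$,
\item[(b)] $\ell$ is prime to $|\Lambda/Q|$,
\item[(c)] $\ell$ is prime to $3$ in the exceptional types, and to $5$ in type $E_8$.
\end{itemize}
Let $\theta$ be an involution of $\Gg$ with fixed subalgebra $\Gk$, and let $\sigma$ be the diagram automorphism in its outer class. We write $\sigma G$ for the corresponding coset in $G\rtimes\langle\sigma\rangle$.

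Put $A=U^\imath_\zeta$, with parameters as in Section \ref{sec:coideal}. For $\theta=1$ this means $A=U_\zeta$. The Frobenius center of $A$ is the coordinate algebra of a smooth variety $\CX$, which comes with a morphism $\kappa:\CX\to\sigma G$. Every irreducible $A$-module is a module over one of the fibers $A_x=A/\Gm_xA$ $(x\in\CX)$.

Fix $x$. The element $\kappa(x)$ is conjugate to $s\exp(e)$, where $s\in\sigma H$ and $e$ is a nilpotent element of the Lie algebra $\Gl$ of $L=Z_G(s)$. The group $L$ is connected reductive with maximal torus $H^\sigma$. Let $X$ and $\Gt$ be the character group and the Lie algebra of $H^\sigma$. Let $\Phi\supset\Phi^+$ and $W_L$ be the roots, the positive roots and the Weyl group of $L$. The center of $A$ gives a decomposition
\[
A_x=\prod_{\mu\in X/(W_L\ltimes\ell X)}A_{x,\mu}.
\]
We take the representatives $\mu$ in the closure $\overline\Ga$ of the alcove
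\[
\Ga=\{\mu\in X\otimes\BR\mid 0<\langle\mu,\alpha^\vee\rangle<\ell\quad(\alpha\in\Phi^+)\}.
\]
Put $\Phi_\mu=\{\alpha\in\Phi\mid\langle\mu,\alpha^\vee\rangle\in\ell\BZ\}$, and let $W_\mu$ be its Weyl group. By Lemma \ref{lem:lattice} we can choose $\varpi_\mu$ in the weight lattice of $\Phi$ such that $\ell\langle\varpi_\mu,\alpha^\vee\rangle=\langle\mu,\alpha^\vee\rangle$ for $\alpha\in\Phi_\mu$.

Let $\tilde\Gl\to\Gl\times_{\Gt/W_L}\Gt$ be the Grothendieck--Springer resolution. Its standard line bundles $\CO(\eta)$ are normalized to be semiample for dominant $\eta$. Let $\CE$ be the tilting bundle of \cite{BM} on $\tilde\Gl$. Let $\CS_e\subset\Gl$ be the Slodowy slice, $\tilde\CS_e\subset\tilde\Gl$ its inverse image, and $\CB_e\subset\tilde\CS_e$ the Springer fiber. Define
\[
\GA_{e,\mu}=\End_{\BC[\CS_e\times_{\Gt/W_L}\Gt/W_\mu]}
\bigl(H^0(\tilde\CS_e,\CE\otimes\CO(-\varpi_\mu))\bigr)^{\op}.
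\]
For $\mu\in\Ga$ this is the non-commutative Springer resolution $\GA_e=\End(\CE|_{\tilde\CS_e})^\op$.

\begin{theorem}\label{thm:1}
The algebra $A_{x,\mu}$ is Morita equivalent to the fiber of $\GA_{e,\mu}$ at $e\in\CS_e$.

More precisely, the completed local ring $S$ of $\CX$ at $x$ is a power series ring over that of $\CS_e$ at $e$, and the factor $A_\mu$ of $S\otimes_{\BC[\CX]}A$ lifting $A_{x,\mu}$ is $S$-linearly Morita equivalent to $S\otimes_{\BC[\CS_e]}\GA_{e,\mu}$. If $\mu\in\Ga$, the bounded derived category of finitely generated $A_\mu$-modules is equivalent to that of coherent sheaves on $\Spec S\times_{\CS_e}\tilde\CS_e$.
\end{theorem}

The proof rests on tensoring $A$-modules with modules over Lusztig's quantum group. The $K$-matrix of \cite{BK} and \cite{Ko2} produces natural operators on these tensor products, and we show that identities among them can be tested on the torus $H$. This replaces highest weight theory and yields translation functors. With their help we prove that each block is a split Azumaya algebra over the regular elements of $\Gl$. There the wall-crossing functors turn out to be the reflection functors which generate $\CE$.

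The test on the torus combines the horizontal trace of \cite{BPW} with trace functions of the kind studied in \cite{EV}. The plan of starting from the most singular block and working in codimension one goes back to Soergel \cite{So} and to \cite{AJS}. Restriction to regular elements is used in a similar way in \cite{BR} and \cite{Vu}.

Let $\CL_b$ $(b\in\mathbf B_e)$ be the complexes on $\tilde\CS_e$ which $R\Hom(\CE,-)$ sends to the irreducible $\GA_e$-modules supported at $e$. These are the irreducible exotic sheaves on $\CB_e$. Their number is $\dim H^*(\CB_e,\BQ)$, and by \cite{BM} their classes are given by Lusztig's canonical basis \cite{Lu}. The function
\[
h_b(\eta)=\chi(\CL_b\otimes\CO(\eta))\qquad(\eta\in X)
\]
is a polynomial, so it can be evaluated on $X\otimes\BQ$. It depends only on $L$, $e$ and $b$.

\begin{theorem}\label{thm:2}
The irreducible $A_{x,\mu}$-modules are in bijection with the elements $b\in\mathbf B_e$ such that $h_b(-\mu/\ell)\ne0$. The module attached to $b$ has dimension
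\[
\ell^{(\dim\Gk-\rank\Gk)/2}\;h_b(-\mu/\ell).
\]
For $\mu\in\Ga$ every $b$ occurs.
\end{theorem}

To prove this we compute the class of the splitting bundle in the rational Grothendieck group. It satisfies a mean value property on $X$, which determines it.

Apart from the factor in front, these answers involve the symmetric pair only through the conjugacy class of $\kappa(x)$. Hence different pairs can be compared.

\begin{theorem}\label{thm:3}
Let $A$ and $A'$ be attached to involutions in the same outer class, with $\dim\Gk\geqq\dim\Gk'$. If $\kappa(x)$ and $\kappa'(x')$ are $G$-conjugate, then
\[
A_x\cong M_{\ell^{(\dim\Gk-\dim\Gk')/2}}(A'_{x'}).
\]
In particular, for an inner involution and any $x$, the matrix algebra of size $\ell^{(\dim\Gg-\dim\Gk)/2}$ over $(U^\imath_\zeta)_x$ is a fiber of $U_\zeta$.
\end{theorem}

For outer involutions, such as the one giving $U'_\zeta(\mathfrak{so}_n)$ with $n\geqq3$, the groups $L$ which occur are not of maximal rank in $G$. The case $\theta=1$ is included in the proofs, and the results of \cite{T2} are not used. We do not treat even $\ell$, or $\ell<h$.

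\subsection{}
Section \ref{sec:U} collects facts on quantum groups and twisted conjugacy. Section \ref{sec:coideal} isolates the two properties of $U^\imath_\zeta$ on which everything depends. Section \ref{sec:center} studies the action of the center on tensor products, and Section \ref{sec:translation} constructs translation functors. The Azumaya properties are established in Section \ref{sec:Azumaya}. The three theorems are proved in Section \ref{sec:irr}.

The value of a character $\lambda$ of a torus at a point $t$ is written $t^\lambda$. Projective modules are always finitely generated.

\section{Quantized enveloping algebras}\label{sec:U}
\subsection{}
Let $B^\pm=HN^\pm$ be opposite Borel subgroups. We write $\alpha_i$, $\varpi_i$ $(i\in I)$ for the simple roots and the fundamental weights, $\rho$ for $\sum_i\varpi_i$, and $W$ for the Weyl group. The invariant form satisfies $(\alpha,\alpha)=2$ for short roots.

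Let $m$ be a sufficiently large power of $2|\Lambda/Q|$, and let $\zeta'$ be the $\ell$-th root of $1$ with $(\zeta')^m=\zeta$. Fractional powers of $\zeta$ are defined by means of $\zeta'$, so they are $\ell$-th roots of $1$. Put $\BF=\BC(q^{1/m})$, and let $\BA\subset\BF$ be the local ring at $q^{1/m}=\zeta'$.

The quantized enveloping algebra $U_\BF$ has generators $k_\lambda$ $(\lambda\in\Lambda)$ and $e_i,f_i$ $(i\in I)$. With $k_i=k_{\alpha_i}$, its coproduct is
\[
\Delta k_\lambda=k_\lambda\otimes k_\lambda,\quad
\Delta e_i=e_i\otimes1+k_i\otimes e_i,\quad
\Delta f_i=f_i\otimes k_i^{-1}+1\otimes f_i.
\]
Let $U_\BA$ be the $\BA$-subalgebra with the same generators, and let $U^L_\BA$ be Lusztig's form. Their specializations are $U_\zeta$ and $U^L_\zeta$. We refer to \cite{DP} and \cite{T1} for the following facts.

The Drinfeld pairing puts $U^\pm_\BA$ and $U^{L,\mp}_\BA$ in duality. The algebra $U_\zeta$ is a domain. Its Frobenius center $Z_{Fr}=Z^-\otimes\BC[\ell\Lambda]\otimes Z^+$ is generated by the $\ell$-th powers of the root vectors and of the $k_\lambda$. It is a Hopf subalgebra, and it is the algebra of coinvariants for the quotient Hopf algebra $\Gu=U_\zeta\otimes_{Z_{Fr}}\BC$, the small quantum group.

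Let $\CC$ be the ribbon category of finite-dimensional $U_\zeta^L$-modules of type $1$. The algebra $U_\zeta$ acts on its objects through $\Gu$, and $H$ acts on them through the weight grading. For weight vectors $v,v'$ of weights $\lambda,\lambda'$ the braiding $c=\mathrm{flip}\circ\CR$ is
\begin{equation}\label{eq:c}
c(v\otimes v')=\zeta^{-(\lambda,\lambda')}\sum_py_pv'\otimes x_pv,
\end{equation}
where $\{x_p\}$ and $\{y_p\}$ are dual bases of the positive and negative parts. By the duality above, $c$ is still defined if one of the two factors is an arbitrary $U_\zeta$-module.

The Frobenius pullback of a $G$-module $V$ is denoted by $V^{[1]}$. Its braiding with any object of $\CC$ is the flip. The elements $\CR_{21}^{-1}$ and $\CR$ of $U_\zeta\otimes\End V^{[1]}$ have coefficients in $Z_{Fr}$. Their values $k_1$ and $k_2$ identify $\Spec Z_{Fr}$ with the group
\[
K=\{(k_1,k_2)=(n_1t,n_2t^{-1})\mid n_1\in N^+,\ n_2\in N^-,\ t\in H\}.
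\]
Here $Z^-$ becomes the algebra of functions of the first factor of $k_1^{-1}\in N^+H$.

We write $\sW(\lambda)\subset\sT(\lambda)\twoheadrightarrow\sH(\lambda)$ for the Weyl, tilting and dual Weyl modules. Modules with a dual Weyl filtration are closed under tensor products, and $\mathrm{Ext}^1$ from a module with a Weyl filtration to such a module vanishes. The Steinberg module $\St=\sT((\ell-1)\rho)$ is projective over $\Gu$, and its weights are equally distributed over $\Lambda/\ell\Lambda$. Projective objects of $\CC$ are tilting, so $\Gu$ acts faithfully on some tilting module. See \cite{An} and \cite{Pa}.

For a map $f:M\otimes V\to M'\otimes V$ with $V\in\CC$, the partial trace is
\[
\ptr_V(f)=(1\otimes\tr_V)(f\circ(1\otimes k_{-2\rho})):M\to M'.
\]
It is the composite of $f\otimes1_{V^*}$ with the coevaluation and the evaluation of $\CC$.

\subsection{}
Let $\sigma$ be a diagram automorphism with $\sigma^2=1$. It acts on $G$, preserving a pinning, and on the quantum groups. For $V\in\CC$ we denote by $V^\sigma$ the same space with the twisted action.

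The torus $H^\sigma$ has character group $X=\Lambda/(1-\sigma)\Lambda$. The quotient torus $H_\sigma=H/(1-\sigma)H$ has character group $\Lambda^\sigma$. The image of $t\in H$ in $H_\sigma$ is written $\bar t$. The map $\lambda\mapsto\lambda+\sigma\lambda$ induces an injection $N:X\to\Lambda^\sigma$. For $\nu\in X$ define $\tau_\nu\in H_\sigma$ by $\tau_\nu^\lambda=\zeta^{(\lambda,\nu)}$.

We recall some results of \cite{St}, \cite{Ja} and \cite{Mo}. The pair $(H_\sigma,W^\sigma)$ is the maximal torus and the Weyl group of a simply-connected simple group $G_\sigma$. Its Weyl denominator is $\delta(a)=\sum_{w\in W^\sigma}\sgn(w)a^{w\rho}$, where $\sgn$ is the sign character of the Coxeter group $W^\sigma$. For dominant $\lambda\in\Lambda^\sigma$, the trace of $\sigma t$ on the irreducible $G$-module of highest weight $\lambda$ is
\begin{equation}\label{eq:twining}
\chi_\lambda(\bar t)=\delta(\bar t)^{-1}\sum_{w\in W^\sigma}\sgn(w)\,\bar t^{\,w(\lambda+\rho)}.
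\end{equation}
The same holds on $\sW(\lambda)$, since the trace of an involution on a weight space is independent of $q$. The $\chi_\lambda$ form a basis of
\[
\GZ=\BC[H_\sigma]^{W^\sigma}\cong\BC[\sigma G]^G.
\]

Every semisimple element of $\sigma G$ is conjugate to some $s=\sigma t_0$ with $t_0\in H$. Its centralizer $L$ is connected, and $W_L$ is the stabilizer of $\bar t_0$ in $W^\sigma$. The roots of $L$ are restrictions to $H^\sigma$ of roots of $G$.

We call the case $G=SL_{2n+1}$, $\sigma\ne1$ the \emph{non-reduced case}. In all other cases $G^\sigma$ is simply-connected with Coxeter number $h$, and the restrictions of the roots of $G$ form its root system. In the non-reduced case $X=\bigoplus_{i=1}^n\BZ\varepsilon_i$ and the restrictions form the system $BC_n$. Moreover
\begin{equation}\label{eq:BC}
\varepsilon_i\in\Phi\iff\bar t_0^{\,N\varepsilon_i}=1,\qquad
2\varepsilon_i\in\Phi\iff\bar t_0^{\,N\varepsilon_i}=-1.
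\end{equation}
Indeed, $\sigma$ interchanges the two root spaces restricting to $\varepsilon_i$, and it acts by $-1$ on the one restricting to $2\varepsilon_i$.

Fix $s$ and put $W_\aff=W_L\ltimes\ell\BZ\Phi$.

\begin{lemma}\label{lem:lattice}
\begin{itemize}
\item[\rm(i)] The map $\nu\mapsto\tau_{2\nu}$ identifies $X/\ell X$ with the $\ell$-torsion of $H_\sigma$.
\item[\rm(ii)] There is a $W_L$-fixed point $a_0\in H_\sigma$ with $a_0^\ell=\bar t_0$.
\item[\rm(iii)] We have $\ell X\cap\BZ\Phi=\ell\BZ\Phi$. The stabilizer in $W_L$ of $\mu\bmod\ell X$ is $W_\mu$.
\item[\rm(iv)] For each $\mu\in X$ a weight $\varpi_\mu$ as in the Introduction exists.
\end{itemize}
\end{lemma}
\begin{proof}
By (a), (b), (c) the form on $\Lambda$ is perfect modulo $\ell$. Since $\ell$ is odd, (i) follows.

We use the fact that a root lattice, divided by the span of any set of roots, has torsion only at bad primes \cite[I.4]{SS}. A prime dividing $\ell$ is odd, is good for $G_\sigma$, and does not divide the order of its center. Since $W_L$ is generated by reflections, the group of $W_L$-coinvariants of $\Lambda^\sigma$ therefore has torsion prime to $\ell$. It is the character group of $(H_\sigma)^{W_L}$, which gives (ii).

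After inverting $2$, this group is isomorphic to $X/\BZ\Phi$ by means of $N$. This gives the first part of (iii). It follows that the stabilizer of $\mu\bmod\ell X$ is the image in $W_L$ of the stabilizer of $\mu$ in $W_\aff$, which is $W_\mu$.

Finally, the primes dividing $\ell$ are good for $L$, so $\BZ\Phi_\mu^\vee$ has index prime to $\ell$ in its saturation in $\BZ\Phi^\vee$. Hence $\mu/\ell$ is integral on this saturation, and it extends to an integral function on $\BZ\Phi^\vee$.
\end{proof}

\begin{lemma}\label{lem:walls}
The alcove $\Ga$ meets $X$. Each wall of $\Ga$ has one of the following properties.
\begin{itemize}
\item[\rm(i)] It contains a point of $X\cap\overline\Ga$ lying on no other wall.
\item[\rm(ii)] We are in the non-reduced case, and the wall is $\langle\cdot,\alpha^\vee\rangle=\ell$ with $\alpha=\pm\varepsilon_i$. There is $\lambda\in X\cap\Ga$ such that $\langle\lambda,\alpha^\vee\rangle=\ell-1$ and $\lambda+\nu\in\overline\Ga$ for all $\nu\in\{\pm\varepsilon_j\}\setminus\{\alpha\}$.
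\end{itemize}
\end{lemma}
\begin{proof}
The hyperplanes $\langle\cdot,\beta^\vee\rangle\in\ell\BZ$, where $\beta$ runs over the restrictions of all roots of $G$, cut $\Ga$ into smaller alcoves. Each wall of $\Ga$ contains a wall of one of these. The small alcoves are permuted transitively by a reflection group preserving $X$, so it suffices to examine the fundamental one.

Suppose first that we are not in the non-reduced case. The points of $X$ in the closed fundamental alcove correspond to integers $m_i\geqq0$ with $\sum_{i\geqq0} n_im_i=\ell$. Here $n_0=1$, the other $n_i$ are the coefficients of the highest coroot of $G^\sigma$, and $\sum n_i=h$. Adjusting $m_0$, we find an interior point, and for each $j\neq0$ a point on the $j$-th wall only. For $j=0$ we must write $\ell-h+1$ as a sum of numbers $n_i$ with $i\ne0$. This is clear if one of them is $1$. Otherwise $h$ is even and one of them is $2$, so it is again possible.

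In the non-reduced case the fundamental alcove is $\ell/2>\mu_1>\dots>\mu_n>0$, and $\ell\geqq2n+1$. Each open wall other than $\mu_1=\ell/2$ meets $X$. For the remaining wall, the interior point $((\ell-1)/2,n-1,\dots,1)$ gives (ii).
\end{proof}

For $V\in\CC$ and $\nu\in X$, let $V[\nu]$ be the sum of the weight spaces of $V$ whose weights restrict to $-\nu$. The sign compensates for the one in \eqref{eq:c}. We call $V$ \emph{basic} if it is a tensor product of modules $\sT(\varpi_i)$.

For each $\nu\in X$ we fix a basic module $V\langle\nu\rangle$ whose highest weight restricts to an element of $W^\sigma(-\nu)$. Then $\dim V\langle\nu\rangle[\nu]=1$, and $V\langle\nu\rangle[\nu']\ne0$ implies that $\nu'$ lies in the convex hull of $W^\sigma\nu$.

\begin{lemma}\label{lem:small}
The elements $\nu\in X$ with $\sT(\varpi_i)[\nu]\ne0$ are pairwise incongruent modulo $\ell X$.
\end{lemma}
\begin{proof}
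In the non-reduced case their coordinates are $0$ or $\pm1$. Otherwise they lie in the convex hull of the orbit of a fundamental weight of $G^\sigma$. Their values on coroots are then integers of absolute value at most $\max n_i\leqq h/2$, and so less than $\ell/2$.
\end{proof}

\section{Coideal subalgebras}\label{sec:coideal}
\subsection{}
Let $A\subset U_\zeta$ be a subalgebra with $\Delta(A)\subset A\otimes U_\zeta$. We call $A$ \emph{$\sigma$-admissible} if the following two conditions hold.
\begin{itemize}
\item[(A1)] $A\cap Z_{Fr}$ is the coordinate algebra of an affine variety $\CX$ on which $K$ acts transitively, and $A$ is free of finite rank over it.
\item[(A2)] There are isomorphisms $J_V:V\to V^\sigma$ of $A$-modules, natural in $V\in\CC$, such that
\[
J_{V\otimes V'}=(J_V\otimes1)\,c_{V'^\sigma,V}\,(J_{V'}\otimes1)\,c_{V,V'}.
\]
Moreover, the operator $\CK_{M,V}=c_{V^\sigma,M}(J_V\otimes1)c_{M,V}$, defined for $U_\zeta$-modules $M$, is given by an element of $A\otimes\End V$.
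\end{itemize}
Under (A2) the map $\CK_{M,V}:M\otimes V\to M\otimes V^\sigma$ is a natural $A$-homomorphism for every $A$-module $M$. We have
\begin{align}
\CK_{M\otimes V,V'}&=(1\otimes c_{V'^\sigma,V})(\CK_{M,V'}\otimes1)(1\otimes c_{V,V'}),\label{eq:K1}\\
\CK_{M,V\otimes V'}&=(\CK_{M,V}\otimes1)\,\CK_{M\otimes V,V'}.\label{eq:K2}
\end{align}
These are identities with first tensor factor in $A$. So they can be checked for $M=U_\zeta$, where they follow from the braid relations (compare \cite[Section 2]{Ko2}).

\begin{lemma}\label{lem:kappa}
Let $A$ be $\sigma$-admissible. There is a morphism $\kappa:\CX\to\sigma G$ such that $\sigma\circ\CK$ acts as $\kappa$ on the Frobenius pullback of every $G\rtimes\langle\sigma\rangle$-module. Its pullback to $K$ has the form $k\mapsto k_1^{-1}g_0k_2$. It is transversal to all $G$-conjugacy classes.
\end{lemma}
\begin{proof}
On Frobenius pullbacks $J_{V\otimes V'}=J_V\otimes J_{V'}$, so $J$ acts on them by an element $j_0\in G$. Put $g_0=\sigma j_0$. By the description of $K$, the operator $\sigma\circ\CK$ is $k_1^{-1}g_0k_2$. Its coefficients lie in $A\cap Z_{Fr}$. Transversality holds because $\Gg\oplus\Gg$ is the sum of $\operatorname{Lie}K$ and the diagonal.
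\end{proof}

The algebra $U_\zeta$ is admissible for $\sigma=1$, with $J$ the ribbon twist. In this case $\kappa(K)=B^+B^-$, which meets every conjugacy class.

\subsection{}
Let $(I_\bullet,\tau)$ be the Satake diagram of $\theta$, and let $w_\bullet$ be the longest element for $I_\bullet$. We may assume that $\theta$ preserves $H$ and acts on $\Lambda$ by $-w_\bullet\tau$. Then $\sigma=-w_0\tau$. The right coideal subalgebra $U^\imath_\BF$ is generated by $e_j,f_j$ $(j\in I_\bullet)$, by $k_\lambda$ $(\lambda\in\Lambda^\theta)$, and by
\[
b_i=f_i+c_iT_{w_\bullet}(e_{\tau i})k_i^{-1}+s_ik_i^{-1}\qquad(i\notin I_\bullet).
\]
We take any parameters $c_i\in\BA^\times$, $s_i\in\BA$ for which the universal $K$-matrix is constructed in \cite{BK} and \cite{Ko2}; the signs used there are absorbed in $c_i$. Every Satake diagram has such parameters, with $s_i=0$ and $c_i$ a constant multiple of a power of $q^{1/2}$. As in \cite{SZ} we put $U^\imath_\BA=U^\imath_\BF\cap U_\BA$ and $U^\imath_\zeta=\BC\otimes_\BA U^\imath_\BA$.

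We use the following results over $\BF$.
\begin{itemize}
\item The universal $K$-matrix $J=\Upsilon\,\xi\,T_{w_\bullet}^{-1}T_{w_0}^{-1}$ has the properties in (A2). The last of them is proved in \cite{Ko2}, and the others in \cite{BK}. Here $\xi$ acts on each weight space by a unit of $\BA$, and $\Upsilon=\sum_\beta\Upsilon_\beta$ with $\Upsilon_\beta\in U^+_{\BF,\beta}$ and $\Upsilon_0=1$.
\item By \cite[Proposition 6.1]{BK}, each skew derivative ${}_ir(\Upsilon_\beta)$ is a sum of terms $u\Upsilon_{\beta'}$ with $u\in U^+_\BA$ and $\beta'<\beta$.
\item Grade $U_\BF$ by $\deg f_i=-\deg e_i=1$ for $i\notin I_\bullet$, the other generators having degree $0$. Write $\gr$ for the span of the components of top degree. Then $\gr U^\imath_\BF$ is the subalgebra $U'_\BF$ generated by all $f_i$, by $e_j$ $(j\in I_\bullet)$ and by $k_\lambda$ $(\lambda\in\Lambda^\theta)$. This is Letzter's basis theorem; see \cite[Section 6]{Ko1}.
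\end{itemize}

\begin{proposition}\label{prop:admissible}
$U^\imath_\zeta$ is a $\sigma$-admissible subalgebra of $U_\zeta$, of rank $\ell^{\dim\Gk}$ over $\BC[\CX]$.
\end{proposition}

For suitable parameters, (A1) and the rank are due to \cite{SZ}, and the integrality of $\Upsilon$ is due to \cite{BW}. We include a short proof which covers all our parameters.

\begin{proof}
The generators of $U^\imath_\BF$ lie in $U_\BA$, and their top components generate $U'_\BA=U'_\BF\cap U_\BA$. Hence $U^\imath_\BA$ has a basis whose top components form a PBW basis of $U'_\BA$. So $A=U^\imath_\zeta$ is a coideal subalgebra of $U_\zeta$, and $\gr A=U'_\zeta$.

Up to a unit of $\BA$, the map ${}_ir$ is adjoint to multiplication by $f_i$ under the Drinfeld pairing. By induction on $\beta$, the element $\Upsilon_\beta$ pairs integrally with all monomials in the $f_i$. Thus $\Upsilon_\beta\in U_\BA^{L,+}$. It follows that $J^{\pm1}$ are functionals on the $\BA$-form of the quantized coordinate algebra. The specialization of this form is the span of the matrix coefficients of $\CC$ (see \cite[Section 3]{T1}), so $J$ acts on $\CC$. The coefficients of $\CK$ lie in $U^\imath_\BF\cap U_\BA$. Therefore (A2) follows by specialization.

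Put $Z'=Z_{Fr}\cap U'_\zeta$. We claim that $\gr(A\cap Z_{Fr})=Z'$. The inclusion $\subset$ is clear, and the part of $Z'$ of degree $0$ lies in $A$.

Let $P=N_PL_\bullet\supset B^+$ be the parabolic subgroup attached to $I_\bullet$, and represent $\theta$ by an element of $\sigma G$. The formula for $J$ gives $g_0\in B^+\theta$. Also $\theta B^-\theta^{-1}\subset P$. Hence
\[
k_1^{-1}g_0k_2\theta^{-1}=k_1^{-1}\cdot g_0\theta^{-1}\cdot\theta k_2\theta^{-1}
\]
lies in $P$. Let $v(k)$ be its $N_P$-component, and let $v_1(k)$ be that of $k_1^{-1}$. For homogeneous $f\in\BC[N_P]$, the function $f\circ v$ belongs to $A\cap Z_{Fr}$ by (A2). Functions of $k_2$ have degree $\leqq0$, and functions of the Levi component of $k_1$ have degree $0$. So the top component of $f\circ v$ is $f\circ v_1$. These functions generate $Z'$ over its part of degree $0$, which proves the claim.

By the PBW theorem $U'_\zeta$ is free over $Z'$ of rank $\ell^{\dim\Gk}$. Hence $A$ is free of this rank over $A\cap Z_{Fr}$, and the latter algebra is finitely generated. Since $K$ is connected and solvable, any non-zero $K$-stable ideal of $A\cap Z_{Fr}$ contains a character $k_{\ell\lambda}$ of $K$. Necessarily $\lambda\in\Lambda^\theta$, so this character is a unit in $A\cap Z_{Fr}$. Thus $K$ is transitive on $\CX$.
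\end{proof}

\begin{remark}{\rm
Since $g_0\in B^+\theta$, the set $\kappa(\CX)$ is $H$-conjugate to $\{k_1^{-1}\theta k_2\mid k\in K\}$. Division by $\theta$ turns this into the set used in \cite{SZ}, and turns conjugacy into $\theta$-twisted conjugacy.}
\end{remark}

From now on $A$ is an arbitrary $\sigma$-admissible algebra.

\section{Center}\label{sec:center}
\subsection{}
We consider two kinds of linear functors $\Sigma$ on $\CC$, each equipped with natural maps $r_{V,Y}:\Sigma(V\otimes Y)\to\Sigma(Y^\sigma\otimes V)$.
\begin{itemize}
\item For an $A$-module $M$, put $\Sigma(V)=M\otimes V$ and $r_{V,Y}=(\CK_{M,Y}\otimes1)(1\otimes c_{V,Y})$.
\item For $t\in H$, put $\Sigma(V)=V$ and $r_{V,Y}(v\otimes y)=ty\otimes v$.
\end{itemize}
In both cases
\begin{equation}\label{eq:r}
r_{V,\BC}=1,\qquad r_{V,Y'\otimes Y}=r_{Y^\sigma\otimes V,Y'}\circ r_{V\otimes Y',Y}.
\end{equation}
In the first case this follows from \eqref{eq:K1}, \eqref{eq:K2} and the braid relation.

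An \emph{annular operator} from $V$ to $V'$ is a formal linear combination of composites of the maps $r$ and the maps $\Sigma(f)$, where $f$ is a morphism of $\CC$. It gives an $A$-homomorphism $M\otimes V\to M\otimes V'$, natural in $M$. It also gives a function $H\to\Hom_\BC(V,V')$, which we call its \emph{symbol}. Symbols map $V[\nu]$ into $V'[\nu]$.

\begin{proposition}\label{prop:symbol}
An annular operator with zero symbol acts as zero on $M\otimes V$ for every $A$-module $M$.
\end{proposition}
\begin{proof}
Let $Y^\vee$ be the dual of $Y$ for which the canonical maps $\mathrm{coev}:\BC\to Y^\vee\otimes Y$ and $\mathrm{ev}:Y\otimes Y^\vee\to\BC$ are morphisms. For a morphism $\varphi:Y^\sigma\otimes V\to V'\otimes Y$ put
\[
\Psi(\varphi)=\Sigma\bigl((1\otimes\mathrm{ev})(\varphi\otimes1)\bigr)\circ r_{V\otimes Y^\vee,Y}\circ\Sigma(1\otimes\mathrm{coev}).
\]
Naturality and \eqref{eq:r} give, for both kinds of $\Sigma$,
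\[
\Psi(\varphi')\Psi(\varphi)=\Psi((\varphi'\otimes1)(1\otimes\varphi)),\qquad
\Psi(\varphi)+\Psi(\varphi')=\Psi(\varphi\oplus\varphi').
\]
They also give $\Sigma(f)=\Psi(f)$ with $Y=\BC$, and $r_{V,Y}=\Psi(1_{Y^\sigma\otimes V\otimes Y})$. So we may assume that the operator is $\Psi(\varphi)$.

Let $\overline U$ be the image of $U^L_\zeta$ in $\End Y$. Define
\[
\phi:\overline U\to\Hom_\BC(V,V'),\qquad\phi(u)=\tr_Y(\varphi\circ(u\otimes1)),
\]
where $\tr_Y$ is the ordinary contraction of the two copies of the space $Y$. The symbol of $\Psi(\varphi)$ is $t\mapsto\phi(t)$. On $M\otimes V$ we have
\begin{equation}\label{eq:Psi}
\Psi(\varphi)=\ptr_Y\bigl((1\otimes\varphi)\,r_{V,Y}\,(1\otimes1\otimes\vartheta_Y)\bigr),
\end{equation}
where $\vartheta_Y$ is the twist produced by $c_{Y^\vee,Y}\circ\mathrm{coev}$. The operators $r_{V,Y}$ and $\vartheta_Y$ are natural in $Y$, so they act on this factor through $\overline U$. Hence $\Psi(\varphi)=\sum_j b_j\otimes\phi(u_j)g_j$ with $b_j\in A$, $u_j\in\overline U$ and $g_j\in\End V$. It remains to show that $\phi|_H=0$ implies $\phi=0$.

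Since $\varphi$ is a morphism, for $x\in U^L_\zeta$ we have
\begin{equation}\label{eq:equiv}
\sum\phi(\sigma(x_{(0)})u)\,x_{(1)}=\sum x_{(0)}\,\phi(ux_{(1)}),
\end{equation}
where $\Delta x=\sum x_{(0)}\otimes x_{(1)}$. The space $\overline U$ is spanned by the products $xyt$ with $x\in U^{L,+}_{\zeta,\beta}$, $y\in U^{L,-}_{\zeta,-\gamma}$ and $t\in H$. We show $\phi(xyt)=0$ by induction on the height of $\beta+\gamma$. Note that $xy$ and $yx$ agree up to terms of smaller height.

Suppose $\beta\ne0$. Taking $u=yt$ in \eqref{eq:equiv} and dropping terms of smaller height, we get
\[
\phi(\sigma(x)yt)=t^\beta k_\beta\,\phi(xyt).
\]
Applying this twice gives $(1-t^{\beta+\sigma\beta}k_{\beta+\sigma\beta})\phi(xyt)=0$. The first factor is invertible for generic $t$, so $\phi(xyt)=0$ for all $t$. If $\beta=0$ and $\gamma\ne0$, the same argument applies with $y$ in place of $x$ and with $u=t$.
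\end{proof}

\subsection{}
The symbols of annular operators from $\BC$ to $\BC$ are the functions $\tr_Y(\varphi t)$ for morphisms $\varphi:Y^\sigma\to Y$. Weyl modules give all the $\chi_\lambda$. Conversely, these traces are additive along the socle filtration. So they are combinations of the traces for $\sigma$-stable irreducible modules, and by unitriangularity they lie in $\GZ$. Proposition \ref{prop:symbol} therefore gives an algebra homomorphism
\[
\GZ\to Z(A),\qquad f\mapsto z_f.
\]
For generic $q$ this is Kolb's construction of the center \cite{Ko2}. Taking for $Y$ a Frobenius pullback, we obtain
\begin{equation}\label{eq:Frob}
z_{f^{(\ell)}}=f\circ\kappa,\qquad\text{where }f^{(\ell)}(a)=f(a^\ell).
\end{equation}

Put $\Gamma_{M,V}=\CK_{M,V^\sigma}\CK_{M,V}\in\End_A(M\otimes V)$. By \eqref{eq:K2} and naturality,
\begin{equation}\label{eq:Gamma}
\Gamma_{M,V\otimes V'}=(\Gamma_{M,V}\otimes1)\,\Gamma_{M\otimes V,V'}.
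\end{equation}
For $\nu\in X$ and $a\in H_\sigma$ put $\gamma_\nu(a)=(a\tau_\nu)^{-N\nu}$. Then $\gamma_{\nu+\nu'}(a)=\gamma_\nu(a)\gamma_{\nu'}(a\tau_{2\nu})$.

\begin{lemma}\label{lem:spectrum}
\begin{itemize}
\item[\rm(i)] The commuting operators $z_f\otimes1$, $\Delta(z_f)$ and $\Gamma$ on $M\otimes V$ are annular. On $V[\nu]$ their symbols are the scalars $f(a)$, $f(a\tau_{2\nu})$ and $\gamma_\nu(a)$, where $a=\bar t\tau_{-\nu}$.
\item[\rm(ii)] The operator $\Gamma_{M,V}\otimes1$ on $M\otimes V\otimes V'$ is annular. Its symbol on $(V\otimes V')[0]$ is triangular, with diagonal entries $\gamma_\nu(\bar t)$ on $V[\nu]\otimes V'[-\nu]$.
\item[\rm(iii)] We have $\ptr_V\Delta(z_f)=z_{f'}$, where
\[
f'(a)=\delta(a)^{-1}\sum_\nu\dim V[\nu]\,(f\delta)(a\tau_{2\nu}).
\]
\end{itemize}
\end{lemma}
\begin{proof}
We may take $f=\chi_\eta$. Put $Y=\sW(\eta)$, with its isomorphism $\sigma:Y^\sigma\to Y$.

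(i) By \eqref{eq:Psi} and \eqref{eq:K1},
\[
z_f\otimes1=\Psi\bigl(c_{V,Y}^{-1}(\sigma\otimes1)\bigr),\qquad
\Delta(z_f)=\Psi\bigl(c_{Y,V}(\sigma\otimes1)\bigr).
\]
A non-zero sum of positive roots never lies in $(1-\sigma)\Lambda$. So only the diagonal term of the braiding contributes to the trace over $Y$, and the symbols on $V[\nu]$ are $f(\bar t\tau_{-\nu})$ and $f(\bar t\tau_\nu)$. The symbol of $\Gamma=r_{\BC,V^\sigma}r_{\BC,V}$ on $V[\nu]$ is $\bar t^{\,-N\nu}$.

(ii) We have $\CK_{M,V}\otimes1=r_{V',V}\,\Sigma(c_{V',V}^{-1})$. On vectors of weight $(\lambda,\lambda')$ its symbol is $t^\lambda\zeta^{(\lambda,\lambda')}$, plus terms which raise $\lambda'$. Compose this with the corresponding map for $V^\sigma$.

(iii) Move one braiding around the partial trace over $V\otimes Y$. This shows that $\ptr_V\Delta(z_f)$ is $z_f$ multiplied by the scalar $\ptr_V(c_{V,Y}c_{Y,V})\in\End_\CC(Y)=\BC$. Evaluation on the highest weight vector shows that this scalar is $\sum_\nu\dim V[\nu]\,\tau_{2\nu}^{\eta+\rho}$. Now use \eqref{eq:twining} and the $W^\sigma$-invariance of $\dim V[\nu]$.
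\end{proof}

\begin{lemma}\label{lem:enough}
Let $V$ be tilting and $n=\dim V[0]$. There are annular operators $\psi_1,\dots,\psi_n$ from $\BC$ to $V$, and $\psi'_1,\dots,\psi'_n$ from $V$ to $\BC$, whose symbols at a generic $t$ are bases of $V[0]$ and of $V[0]^*$.
\end{lemma}
\begin{proof}
Let $v\in V[0]$ be a weight vector. Its weight is $\sigma\eta-\eta$, where $\eta\in\Lambda$ can be taken arbitrarily dominant. By Frobenius reciprocity and the defining relations of Weyl modules, there is then a morphism $\sW(\sigma\eta)\to V\otimes\sH(\eta)$ whose component between the highest weight vectors is $v$. By the vanishing of $\mathrm{Ext}^1$ it extends and lifts to
\[
\varphi:\sT(\eta)^\sigma=\sT(\sigma\eta)\to V\otimes\sT(\eta).
\]
The symbol of $\Psi(\varphi)$ is $t^\eta v+\sum_{\eta'<\eta}t^{\eta'}v_{\eta'}$. Letting $v$ run through a basis, we obtain the $\psi_j$. The $\psi'_j$ are obtained in the same way from morphisms $\sT(\eta)^\sigma\to\sT(\eta)\otimes V^*$.
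\end{proof}

\section{Translation functors}\label{sec:translation}
\subsection{}
Fix $x\in\CX$, and let $s,e,L,S$ be as in the Introduction. Consider the map $(g,y)\mapsto g^{-1}s\exp(y)g$, for $g\in G$ and $y$ in the formal neighborhood of $e$ in $\CS_e$. Its differential is surjective, because $1-\Ad(s\exp e)$ is invertible on $\Gg/\Gl$. It identifies $T_e\CS_e$ with the normal space of the conjugacy class. Hence over $S$ we can write
\[
\kappa=g^{-1}s\exp(y)g,\qquad g\in G(S),\quad y\in\CS_e(S).
\]
By Lemma \ref{lem:kappa} the differential of $y$ is surjective. So $S$ is a power series ring over the completed local ring of $\CS_e$ at $e$.

Choose $a_0$ as in Lemma \ref{lem:lattice}. Let $R$ be the completed local ring of $H_\sigma$ at $a_0$, and let $a\in H_\sigma(R)$ be the tautological point. Writing $a=a_0\exp(\xi/\ell)$, we identify $R$ with the completion of $\BC[\Gt]$ at $0$, compatibly with $W_L$. In particular roots are elements of $R$. Put
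\[
\tS=S\otimes_{R^{W_L}}R,\qquad\CZ=\Spec\tS,\qquad\CV=\Spec S\times_{\Gl}\tilde\Gl.
\]
In $\tS$ we have $f\circ\kappa=f(a^\ell)$ for $f\in\GZ$.

Let $\CZ^r\subset\CZ$ be the open set on which $y$ is a regular element of $\Gl$. Put $\Bbbk=\Frac R$. Base change from $R$ to $\Bbbk$ is indicated by a superscript $\circ$, and we refer to it by the word \emph{generically}. Thus $\CZ^\circ$ is the generic fiber of $\CZ\to\Spec R$.

\begin{lemma}\label{lem:geometry}
\begin{itemize}
\item[\rm(i)] The schemes $\CV$ and $\CZ^r$ are regular, and $\CV\to\CZ$ is an isomorphism over $\CZ^r$. The complement of $\CZ^r$ has codimension at least $2$ in $\CV$, in $\CZ$, and in each fiber of the flat morphism $\CZ\to\Spec R$.
\item[\rm(ii)] For each prime $\Gp\subset R$ the local ring $\tS/\Gp\tS$ is a domain. It is normal if $R/\Gp$ is normal.
\item[\rm(iii)] A line bundle on $\CZ^r$ which is trivial on $\CZ^\circ$ is trivial.
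\end{itemize}
\end{lemma}
\begin{proof}
The analogue of (i) for $\tilde\Gl\to\Gl\times_{\Gt/W_L}\Gt$ is standard. By Kostant's theorem $\Gl\to\Gt/W_L$ is flat with normal fibers. These properties pass to $\CS_e$ because $L\times\CS_e\to\Gl$ is smooth, and then to $S$ by excellence. This gives (i).

If $R'$ is the normalization of $R/\Gp$, the same facts show that the local ring $\tS\otimes_RR'$ is normal. By flatness it contains $\tS/\Gp\tS$, which gives (ii). By (ii), every prime divisor of $\CZ$ disjoint from $\CZ^\circ$ is cut out by an irreducible element of $R$. This gives (iii).
\end{proof}

For $\mu\in X$ put $a_\mu=a\tau_{2\mu}\in H_\sigma(R)$ and $S_\mu=\tS^{W_\mu}$. By \eqref{eq:Frob}, $\hat A=S\otimes_{\BC[\CX]}A$ is an algebra over $S\otimes_{\GZ^{(\ell)}}\GZ$. By Lemma \ref{lem:lattice}, the maps $f\mapsto f(a_\mu)$ identify the latter ring with $\prod_\mu S_\mu$, where $\mu$ runs over $X/(W_L\ltimes\ell X)$. Accordingly
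\[
\hat A=\prod_\mu A_\mu.
\]
Each $A_\mu$ is an $S_\mu$-algebra which is free over $S$. We put $A_{x,\mu}=A_\mu\otimes_S\BC$.

For any $\mu\in X$ put $\tA_\mu=\tS\otimes_{S_\mu}A_\mu$. Its modules are the $\tS\otimes_S\hat A$-modules on which $z_f=f(a_\mu)$ for all $f$. Let $\CM_\mu$ be the category of $\tA_\mu^\circ$-modules. It depends only on $\mu\bmod\ell X$. Since $\delta$ is the Weyl denominator of a simply-connected group,
\begin{equation}\label{eq:delta}
\delta(a_\mu)\in R^\times\cdot\prod_{\alpha\in\Phi_\mu\cap\Phi^+}\alpha.
\end{equation}

For $V\in\CC$ the functor $-\otimes V$ acts $S$-linearly on $\hat A$-modules. It has the two-sided adjoint $-\otimes V^*$, so it preserves projectives.

\subsection{}
Let $M$ be an $\tA_\mu$-module. The ring $R\otimes\GZ[\Gamma]$ acts on $M\otimes V$, with $R$ acting through $M$ and $f\in\GZ$ acting as $\Delta(z_f)$.

\begin{lemma}\label{lem:factor}
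This action factors through the image of the homomorphism
\[
R\otimes\GZ[\Gamma]\to\prod_{V[\nu]\ne0}R,\qquad
f\mapsto(f(a_{\mu+\nu}))_\nu,\quad\Gamma\mapsto(\gamma_\nu(a_\mu))_\nu.
\]
\end{lemma}
\begin{proof}
By Proposition \ref{prop:symbol} and Lemma \ref{lem:spectrum} (i), the action of $\GZ\otimes\GZ[\Gamma]$ factors through its image $C$ in $\prod_\nu\BC[H_\sigma]$. The ring $C$ is reduced, and it is finite and torsion-free over the first copy of $\GZ$. The map $\GZ\to R$, $f\mapsto f(a_\mu)$, is flat. Hence $R\otimes_\GZ C$ embeds in the reduced ring $\Bbbk\otimes_\GZ C$. The set of $\nu$ with $V[\nu]\neq0$ is $W^\sigma$-stable, so the points of the latter ring are exactly those in the statement.
\end{proof}

The elements $\gamma_\nu(a_\mu)$ are distinct. So for $M\in\CM_\mu$ the operator $\Gamma$ is diagonalizable, and its eigenprojections $p_\nu$ are polynomials in $\Gamma$ over $\Bbbk$. We obtain functors
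\[
F^V_\nu:\CM_\mu\to\CM_{\mu+\nu},\qquad F^V_\nu(M)=p_\nu(M\otimes V),
\]
which are exact in $M$ and in $V$. By \eqref{eq:Gamma},
\begin{equation}\label{eq:mult}
F^{V\otimes V'}_\nu=\bigoplus_{\nu'}F^{V'}_{\nu-\nu'}F^V_{\nu'}.
\end{equation}
Put $F_\nu=F_\nu^{V\langle\nu\rangle}$.

\begin{proposition}\label{prop:generic}
Each $F_\nu$ is an equivalence, and $F_{\nu'}F_\nu\cong F_{\nu+\nu'}$. For tilting $V$ we have $F^V_\nu\cong F_\nu^{\oplus\dim V[\nu]}$. For $\eta\in X$ we have $F_{\ell\eta}\cong-\otimes\CO(-\eta)$.
\end{proposition}
\begin{proof}
Let $V$ be tilting. The projection
\[
p_0=\prod_{\nu\ne0,\ V[\nu]\ne0}\frac{\Gamma-\gamma_\nu}{1-\gamma_\nu}
\]
has coefficients in $\Frac\GZ$, and its symbol is the projection onto $V[0]$. Take $\psi_j,\psi'_j$ as in Lemma \ref{lem:enough}, and let $(g_{ij})$ be the inverse of the matrix $(\psi_i'\psi_j)$ over $\Frac\GZ$. Then $p_0$ and $\sum g_{ij}\psi_i\psi'_j$ have the same symbol. After clearing denominators, Proposition \ref{prop:symbol} shows that they are equal.

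Thus $F_0^V\cong\Id^{\oplus\dim V[0]}$. Under this isomorphism an annular operator acts on $F^V_0$ by a matrix over $\Frac\GZ\subset\Bbbk$, namely the matrix of its symbol on $V[0]$ in the basis $\psi_j$. Applying this to $V\otimes V'$ and using Lemma \ref{lem:spectrum} (ii), we obtain
\[
F^{V'}_{-\nu}F^V_\nu\cong\Id^{\oplus\dim V[\nu]\cdot\dim V'[-\nu]}
\]
for tilting $V$ and $V'$. Hence $F_\nu$ and $F_{-\nu}$ are mutually inverse, and the formula for $F_\nu^V$ follows.

The functor $F_{-\nu-\nu'}F_{\nu'}F_\nu$ is cut out of the functor $F_0$ of a triple tensor product by a $\Bbbk$-linear combination of annular operators. So it is a sum of copies of $\Id$. Being an equivalence, it is isomorphic to $\Id$.

Finally, let $V$ be an irreducible $G$-module whose highest weight $\lambda$ restricts into $W^\sigma(-\eta)$. Then $V^{[1]}$ is the only composition factor of $\sT(\ell\lambda)$ which contributes to the line $\sT(\ell\lambda)[\ell\eta]$. So $F_{\ell\eta}\cong F_{\ell\eta}^{V^{[1]}}$. On $M\otimes V^{[1]}$ the algebra $A$ acts through $M$, and $\Gamma$ acts as $\kappa^2$. Over $\CZ^\circ$ the eigenbundle of $\kappa^2$ in $V\otimes\CO$ with eigenvalue $\gamma_{\ell\eta}(a_\mu)=(a^\ell)^{-N\eta}$ is $\CO(-\eta)$.
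\end{proof}

\subsection{}
Central characters separate only the orbits of $W_L\ltimes\ell X$. The next lemma separates the smaller orbits of $W_\aff$.

\begin{lemma}\label{lem:idempotent}
Let $V$ be basic and $\mu\in X$.
\begin{itemize}
\item[\rm(i)] $\ptr_V(p_\nu)=\dim V[\nu]\cdot\delta(a_{\mu+\nu})/\delta(a_\mu)$.
\item[\rm(ii)] For each $W_\aff$-orbit $O\subset X$, the idempotent $p_O=\sum_{\mu+\nu\in O}p_\nu$ lies in $A_\mu\otimes\End V$.
\end{itemize}
\end{lemma}
\begin{proof}
First let $V=\sT(\varpi_i)$. Let $\Gp$ be a prime of $R$ containing no root. Suppose that $wa_{\mu+\nu}\equiv a_{\mu+\nu'}\bmod\Gp$ for some $w\in W^\sigma$. Then $w$ fixes $a^\ell\bmod\Gp$, so $w=1$. Lemma \ref{lem:small} now gives $\nu=\nu'$.

Thus $\GZ$ separates the points $a_{\mu+\nu}$ modulo every such $\Gp$. By Lemma \ref{lem:factor} and the Chinese remainder theorem, $p_\nu$ has poles only along roots. For $\Gp=0$ the same separation, together with Lemma \ref{lem:spectrum} (iii), gives (i). Both conclusions pass to all basic $V$ by \eqref{eq:mult}.

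Next we show that $p_O$ has no pole along $\alpha\in\Phi$. Suppose that the components $\nu$ and $\nu'$ of the homomorphism in Lemma \ref{lem:factor} agree modulo $\alpha$. By the Chinese remainder theorem it suffices to prove that $\mu+\nu$ and $\mu+\nu'$ are $W_\aff$-conjugate.

Agreement on $\GZ$ gives $wa_{\mu+\nu}\equiv a_{\mu+\nu'}$ for some $w$. Taking $\ell$-th powers shows that $w\in\{1,s_\alpha\}$. Hence
\[
\mu+\nu'-w(\mu+\nu)\in\ell X.
\]
Agreement on $\Gamma$ shows that $a^{N(\nu-\nu')}$ is congruent to an $\ell$-th root of $1$. Hence $\nu-\nu'\in\BQ\alpha$ and $\bar t_0^{\,N(\nu-\nu')}=1$. Also $\nu-\nu'$ lies in the image of $Q$. In this lattice $\alpha$ is primitive, unless we are in the non-reduced case and $\alpha=\pm2\varepsilon_i$. In that case \eqref{eq:BC} excludes odd multiples of $\varepsilon_i$. Therefore $\nu-\nu'\in\BZ\alpha$, and the displayed element lies in $\ell X\cap\BZ\Phi=\ell\BZ\Phi$.

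So $p_O$ has no poles in codimension one. The $\tS$-module $\tA_\mu$ is reflexive, since it is free over $S$. Hence $p_O\in\tA_\mu\otimes\End V$. An element $w\in W_\mu$ carries $p_\nu$ to $p_{w\nu}$, and $\mu+w\nu\in W_\aff(\mu+\nu)$. Thus $p_O$ is $W_\mu$-invariant, which proves (ii).
\end{proof}

Let $\lambda\in X\cap\Ga$ and $\mu\in X\cap\overline\Ga$. Note that $S_\lambda=\tS$. Take $V=V\langle\lambda-\mu\rangle$ and $O=W_\aff\lambda$. For an $A_\mu$-module $M$ define
\[
T_\mu^\lambda M=p_O(M\otimes V).
\]
This functor is exact and preserves projectives. Its right adjoint $T^\mu_\lambda$ is a direct summand of $-\otimes V^*$, so it has the same two properties.

\begin{proposition}\label{prop:translation}
The functor $T=T_\mu^\lambda$ is $S_\mu$-linear, with values in $A_\lambda$-modules. For projective $A_\mu$-modules $P$ and $P'$ we have
\[
(TP)^\circ\cong F_{\lambda-\mu}\bigl((\tS\otimes_{S_\mu}P)^\circ\bigr),\qquad
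\Hom(TP,TP')\cong\tS\otimes_{S_\mu}\Hom(P,P').
\]
\end{proposition}
\begin{proof}
The points of $O$ nearest to $\mu$ are $\mu+w(\lambda-\mu)$ for $w\in W_\mu$. So $p_O=\sum_{w\in W_\mu}p_{w(\lambda-\mu)}$. On the $w$-th summand $z_f$ acts as $w(f(a_\lambda))$. Hence $TP$ is an $A_\lambda$-module, and $g\in S_\lambda=\tS$ acts on the $w$-th summand as $w(g)$. This gives the linearity, first on projectives and then in general. The summand for $w=1$ gives the first formula.

By Lemma \ref{lem:idempotent} (i), the partial trace of the endomorphism $g$ of $TP$ is
\[
\partial(g)=\sum_{w\in W_\mu}w\bigl(g\,\delta(a_\lambda)/\delta(a_\mu)\bigr)\in S_\mu.
\]
By \eqref{eq:delta}, $\partial$ is multiplication by a unit followed by the top divided difference operator of $W_\mu$. So $(g,g')\mapsto\partial(gg')$ is a perfect pairing on $\tS$ over $S_\mu$. Choose dual bases $\{g_i\}$ and $\{g^i\}$.

The natural map $\tS\otimes_{S_\mu}\Hom(P,P')\to\Hom(TP,TP')$ now has the left inverse $\varphi\mapsto\sum_i g_i\otimes\ptr_V(g^i\varphi)$. It is generically bijective because $F_{\lambda-\mu}$ is an equivalence. Its target is torsion-free, so it is bijective.
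\end{proof}

\section{Azumaya properties}\label{sec:Azumaya}
\subsection{}
We begin with the most singular block. For $U_\zeta$ the following result goes back to Brown and Gordon \cite{BG}.

\begin{proposition}\label{prop:Steinberg}
We have $A_0\cong M_d(S)$ for some $d>0$.
\end{proposition}
\begin{proof}
Since $A$ is a domain of characteristic $0$, its general fiber is semisimple. By (A1) there is $k\in K$ such that $A_{xk}$ is semisimple. Let $Y$ be a non-zero finite-dimensional $U_\zeta$-module with Frobenius character $k$.

For any finite-dimensional $A_x$-module $M$, the $A_{xk}$-module $M\otimes Y$ is projective. Hence, by adjunction, $M\otimes Y\otimes Y^\vee\otimes\St$ is projective over $A_x$. The surjection $Y\otimes Y^\vee\otimes\St\to\St$ of $\Gu$-modules splits. Therefore $M\otimes\St$ and $M\otimes\St\otimes\St^*$ are projective over $A_x$.

Put $f=\delta^{(\ell)}/\delta\in\GZ$. Lemma \ref{lem:spectrum} (iii) gives $\ptr_{\St}\Delta(z_f)=(\dim\St)z_f$. We have $f(a_0)\ne0$, because $a_0$ and $a_0^\ell$ have the same stabilizer. So every $A_{x,0}$-module $M$ is a direct summand of $M\otimes\St\otimes\St^*$. Thus $A_{x,0}$ is semisimple, and $A_0$ is a product of matrix algebras over $S$. It is non-zero, since all the categories $\CM_\mu$ are equivalent.

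It remains to show that there is only one factor. Let $P$ be an indecomposable projective $A_0$-module. Write $S'=\Frac S$, $A'=S'\otimes_S\hat A$ and $P'=S'\otimes_SP$. In the semisimple algebra $A'$, let $\epsilon$ be the central idempotent belonging to the irreducible modules which occur in $P'\otimes V$ for some tilting $V$.

This class of modules is stable under tensoring with tilting modules. By adjunction, so is the complementary class. Hence $\Delta(\epsilon)=\epsilon\otimes1$ on $A'\otimes V$ for all tilting $V$, and so this equality holds in $A'\otimes\Gu$. The $\Gu$-coinvariants of $A$ are $A\cap Z_{Fr}$. Therefore $\epsilon\in S'$, and $\epsilon=1$.

On the other hand, over $\Frac\tS$ the component of $P\otimes V$ in the block $A_0$ is $\bigoplus_\eta F^V_{\ell\eta}(P)$. By Proposition \ref{prop:generic} this is a multiple of $P$. So $P$ is the only indecomposable projective $A_0$-module.
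\end{proof}

Let $P_0$ be this module, and put
\[
\BE_\mu=F_\mu\bigl((\tS\otimes_SP_0)^\circ\bigr)\in\CM_\mu\qquad(\mu\in X).
\]
It is a projective generator with endomorphism ring $\tS^\circ$. So $\BE_\mu$ is a vector bundle on $\CZ^\circ$, and $\tA_\mu^\circ=\End(\BE_\mu)$. We write $w^*$ for transport of structure by $w\in W_L$. From Proposition \ref{prop:generic} and the construction of the $p_\nu$ we get
\begin{equation}\label{eq:E}
F_\nu\BE_\mu\cong\BE_{\mu+\nu},\qquad
\BE_{\mu+\ell\eta}\cong\BE_\mu\otimes\CO(-\eta),\qquad
w^*\BE_\mu\cong\BE_{w\mu}.
\end{equation}

\subsection{}
Let $\lambda\in X\cap\Ga$ and $P_\lambda=T_0^\lambda P_0$. By Proposition \ref{prop:translation} we have $\End(P_\lambda)=\tS$ and $P_\lambda^\circ=\BE_\lambda$. Put
\[
\BV_\lambda=\Hom_{A_\lambda}(P_\lambda,-).
\]
For projective $P$ the $\tS$-module $\BV_\lambda P$ is free over $S$. So it is reflexive, and it is locally free on $\CZ^r$. We identify reflexive modules with their restrictions to $\CZ^r$.

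\begin{proposition}\label{prop:V}
On $\CZ^r$ we have $A_\lambda\cong\CEnd(P_\lambda)$. The functor $\BV_\lambda$ is fully faithful on projective modules.
\end{proposition}
\begin{proof}
Let $P$ be a projective $A_\lambda$-module and $V=V\langle\lambda\rangle$. By Proposition \ref{prop:Steinberg}, composition is a perfect $S$-valued pairing between $\Hom(P_0,P\otimes V^*)$ and $\Hom(P\otimes V^*,P_0)$. Apply adjunction and pass to the summand $P_\lambda$ of $P_0\otimes V$. We find that
\[
\Hom(P_\lambda,P)\times\Hom(P,P_\lambda)\to S,\qquad
(\varphi,\psi)\mapsto\ptr_V(\psi\varphi)=\partial(\psi\varphi),
\]
is perfect. Since $\partial$ generates the $\tS$-module $\Hom_S(\tS,S)$, composition identifies $\Hom(P,P_\lambda)$ with $\Hom_{\tS}(\BV_\lambda P,\tS)$.

Hence on $\CZ^r$ the evaluation $P_\lambda\otimes_{\tS}\BV_\lambda P\to P$ is locally a split injection. It is generically surjective, and $P$ is torsion-free. So it is an isomorphism on $\CZ^r$. Taking $P=A_\lambda$ gives the first assertion. The second follows by reflexivity.
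\end{proof}

For $\mu\in X\cap\overline\Ga$ put $\CN_\mu=\BV_\lambda T_\mu^\lambda A_\mu$. Propositions \ref{prop:translation} and \ref{prop:V} give
\begin{equation}\label{eq:N}
\End_{\tS}(\CN_\mu)=\tA_\mu^\op,\qquad\CN_\mu^\circ\cong\BE_\mu^*.
\end{equation}
Let $\pi_\mu:\CZ^r\to\CZ^r/W_\mu$ be the quotient map. It is finite and flat.

\begin{proposition}\label{prop:singular}
There is a vector bundle $\CN'_\mu$ on $\CZ^r/W_\mu$ such that $A_\mu^\op\cong\CEnd(\CN'_\mu)$ there, and $\CN_\mu\cong\pi_\mu^*\CN'_\mu\otimes\CO(\varpi_\mu)$ as right $\tA_\mu$-modules.
\end{proposition}
\begin{proof}
Put $\CN=\CN_\mu\otimes\CO(-\varpi_\mu)$, and let $w\in W_\mu$. Since $w\mu-\mu=\ell(w\varpi_\mu-\varpi_\mu)$, formulas \eqref{eq:E} and \eqref{eq:N} show that the $\tA_\mu$-modules $w^*\CN$ and $\CN$ are generically isomorphic. Both are splitting bundles on $\CZ^r$, so they differ by a line bundle. It is trivial by Lemma \ref{lem:geometry} (iii). Hence $w$ lifts to a semilinear automorphism $\tilde w$ of $\CN$ commuting with $A_\mu$. The lift is unique up to $\tS^\times$.

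Let $\CZ_0$ be the closed fiber of $\CZ\to\Spec R$. The group $W_\mu$ acts trivially on $\CZ_0$, so over $\CZ_0\cap\CZ^r$ the lift $\tilde w$ acts by an invertible function. By Lemma \ref{lem:geometry} this function comes from a unit of $\tS$, and we normalize it to be $1$. The lifts then multiply according to a $2$-cocycle with values in $1+\Gm_R\tS$. This group is uniquely divisible, so the lifts can be corrected to an action of $W_\mu$ with the same normalization.

Over the irreducible divisor $\alpha=0$, a reflection $s_\alpha\in W_\mu$ acts by a function whose square is $1$. By the normalization this function is $1$. Put $\CN_\mu'=(\pi_{\mu*}\CN)^{W_\mu}$. At points of codimension at most one the inertia groups act trivially on the fibers of $\CN$. So the map $\pi_\mu^*\CN'_\mu\to\CN$ of vector bundles is an isomorphism at these points, and hence everywhere. Taking $W_\mu$-invariants in \eqref{eq:N} completes the proof.
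\end{proof}

Let $P$ be a projective $A_\lambda$-module. Then $T_\lambda^\mu P=\Hom_{\tS}(\CN_\mu,\BV_\lambda P)$. Also $\BV_\lambda T_\mu^\lambda=\CN_\mu\otimes_{A_\mu}-$. Hence Proposition \ref{prop:singular} yields
\begin{align}
\End_{A_\mu}(T^\mu_\lambda P)&\cong\End\bigl(\pi_{\mu*}(\BV_\lambda P\otimes\CO(-\varpi_\mu))\bigr),\label{eq:onto}\\
\BV_\lambda T_\mu^\lambda T_\lambda^\mu P&\cong\CO(\varpi_\mu)\otimes\pi_\mu^*\pi_{\mu*}(\BV_\lambda P\otimes\CO(-\varpi_\mu)).\label{eq:cross}
\end{align}

\section{Irreducible modules}\label{sec:irr}
\subsection{}
Consider a wall $\omega$ of $\Ga$, given by $\langle\cdot,\alpha^\vee\rangle=j\ell$ with $j\in\{0,1\}$. Choose a weight $\varpi$ of $\Phi$ with $\langle\varpi,\alpha^\vee\rangle=j$. The group $W_L$ acts on the part of $\tilde\Gl$ lying over regular elements. Let $\pi$ be the quotient of this part by $s_\alpha$. For a vector bundle $\CF$ on this part, or on $\CZ^r$, put
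\[
\Xi_\omega\CF=\CO(\varpi)\otimes\pi^*\pi_*(\CF\otimes\CO(-\varpi)).
\]
We use the theorem of Bezrukavnikov and Mirkovi\'c in the following form.

\begin{theorem}[{\cite[Theorem 1.5.1 and Section 2]{BM}}]\label{thm:BM}
There is a tilting generator $\CE$ on $\tilde\Gl$ which contains $\CO$ as a summand and defines the exotic $t$-structure. Over the regular elements it is a direct sum of bundles of the form $\Xi_{\omega_1}\cdots\Xi_{\omega_n}\CO$.
\end{theorem}

In \cite{BM} the bundle $\CE$ is obtained from $\CO$ by reflection functors. For a wall through the origin, the reflection functor is push-forward followed by pull-back along the map to a partial Grothendieck resolution. For the other walls it is a conjugate of such a functor by an element of the extended affine braid group. Over the regular elements this group acts through the action of $W_L$ and twists by line bundles. So the reflection functors restrict to the $\Xi_\omega$.

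\begin{proposition}\label{prop:wall}
The class of bundles $\BV_\lambda P$, with $P$ projective, does not depend on $\lambda\in X\cap\Ga$. It is stable under every $\Xi_\omega$.
\end{proposition}
\begin{proof}
Let $\lambda,\lambda'\in X\cap\Ga$. The bundles $\BV_\lambda T_{\lambda'}^\lambda A_{\lambda'}$ and $\BV_{\lambda'}A_{\lambda'}$ both split $A_{\lambda'}^\op$, and generically both are $\BE^*_{\lambda'}$. By Lemma \ref{lem:geometry} (iii) they are isomorphic. So $\BV_\lambda T_{\lambda'}^\lambda\cong\BV_{\lambda'}$, which gives the independence.

For a wall as in Lemma \ref{lem:walls} (i), stability follows from \eqref{eq:cross}.

Now let $\alpha$ and $\lambda$ be as in Lemma \ref{lem:walls} (ii). This wall contains no weight, and we construct the wall-crossing functor directly. Let $V=\sT(\varpi_1)$ be the vector representation. Its restricted weights are $0$ and $\pm\varepsilon_j$, each with multiplicity one. For $O=W_\aff\lambda$, the choice of $\lambda$ gives $p_O=p_0+p_\alpha$. Define an exact functor on $A_\lambda$-modules by $\Theta M=p_O(M\otimes V)$, and put $\CG=\BV_\lambda\Theta P_\lambda$.

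The ring $\tS$ acts on $\CG$ on the left through $A_\lambda$, and on the right through $\End(P_\lambda)$. By Proposition \ref{prop:V}, on $\CZ^r$ we have $\BV_\lambda\Theta\cong\CG\otimes_{\tS}\BV_\lambda$. Generically $\Theta P_\lambda=\BE_\lambda\oplus\BE_{\lambda+\alpha}$. The two actions agree on the first summand and differ by $s_\alpha$ on the second. Hence $\CG$ is a sheaf on
\[
\CZ^{(2)}=\CZ^r\times_{\CZ^r/s_\alpha}\CZ^r,
\]
which consists of two copies of $\CZ^r$ glued along the divisor $\alpha=0$. By \eqref{eq:E},
\[
s_\alpha^*\BE_{\lambda+\alpha}\cong\BE_{\lambda-\ell\alpha}\cong\BE_\lambda\otimes\CO(\alpha).
\]
So the generic restrictions of $\CG$ to the two copies are $\CO$ and $\CO(\alpha)$. The kernel $\CO(\varpi)\boxtimes\CO(-\varpi)$ of $\Xi_\omega$ has the same generic restrictions.

A line bundle on $\CZ^{(2)}$ is determined by its generic restrictions. Indeed, its restrictions to the two copies are determined by Lemma \ref{lem:geometry} (iii). By parts (i) and (ii) of that lemma, any change of the gluing comes from a unit of $\tS$. Thus it remains to prove that $\CG$ is a line bundle.

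As a right module $\CG$ is locally free of rank $2$ on $\CZ^r$. The structure sheaf of $\CZ^{(2)}$ has the basis $1$ and $D=\alpha\otimes1-1\otimes\alpha$. So if $\CG$ is not a line bundle, there is a point $\Gp\in\CZ^r$ on the divisor $\alpha=0$ such that $D$ acts as zero on the fiber of $\CG$ at $\Gp$.

By \eqref{eq:BC} we have $\bar t_0^{\,N\alpha}=1$. Since $s_\alpha$ fixes $a$ modulo $\alpha$ and $\ell$ is odd, it follows that $a^{N\alpha}\equiv1\bmod\alpha$. Together with $\langle\lambda,\alpha^\vee\rangle=\ell-1$ this gives $\gamma_\alpha(a_\lambda)\equiv1\bmod\alpha$. Hence $\Gamma$ acts on $\CG$ as $1+gD$ for some $g\in R$.

Let $M$ be the fiber of $P_\lambda$ at $\Gp$. Then $\Theta M\cong M^{\oplus2}$, and $\Gamma=1$ on $\Theta M$. Therefore $\Theta^2M\cong M^{\oplus4}$. It is the image of an idempotent $p$ on $M\otimes V\otimes V$ such that
\[
\Gamma_1p=p=p\,\Gamma_2,\qquad\text{where }\Gamma_1=\Gamma_{M,V}\otimes1,\quad\Gamma_2=\Gamma_{M\otimes V,V}.
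\]
By \eqref{eq:K1}, omitting identity factors,
\[
\Gamma_2=c_{V,V}\;\CK_{M,V^\sigma}\;(c_{V,V^\sigma}c_{V^\sigma,V})\;\CK_{M,V}\;c_{V,V}.
\]
The module $V^\sigma\otimes V\cong V^*\otimes V$ is the sum of the adjoint module and $\BC$. The double braiding acts on the first summand by $\zeta^{-2/(2n+1)}$. Put $\bar c=\zeta^{-1/(2n+1)}c_{V,V}$. It follows that $\bar c\,\Gamma_1\bar c-\Gamma_2$ has rank at most $\dim M$.

On the other hand we have the Hecke relation $\bar c-\bar c^{-1}=\zeta^{-1}-\zeta$. It gives
\[
p\,(\bar c\,\Gamma_1\bar c-\Gamma_2)\,\bar c^{-1}p=p(\bar c-\bar c^{-1})p=(\zeta^{-1}-\zeta)p.
\]
The right side has rank $4\dim M$. This contradiction shows that $\CG$ is a line bundle.
\end{proof}

\subsection{}
We now prove Theorem \ref{thm:1}. Let $\CE_\CV$ be the pullback of $\CE$ to $\CV$. It is a tilting generator, because $\CS_e$ is a transversal slice and $S$ is flat over $\CS_e$. Put $\GA=\End(\CE_\CV)^\op=S\otimes_{\BC[\CS_e]}\GA_e$. Then $R\Hom(\CE_\CV,-)$ is an equivalence between the bounded derived categories of coherent sheaves on $\CV$ and of finitely generated $\GA$-modules. Since $\CV$ is regular, every such module has finite projective dimension.

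Fix $\lambda\in X\cap\Ga$. We have $\BV_\lambda P_\lambda=\CO$. By Theorem \ref{thm:BM} and Proposition \ref{prop:wall}, there is a projective $A_\lambda$-module $P$ with $\BV_\lambda P\cong\CE_\CV$ on $\CZ^r$. By Proposition \ref{prop:V} and Lemma \ref{lem:geometry} (i) we have $\End(P)^\op=\GA$, and $P_\lambda$ is a summand of $P$.

We show that $P$ is a generator. The algebra $\GA$ is free over $S$. The trace on $\CEnd(\CE_\CV)$ over $\CZ^r$ gives
\[
\GA\cong\Hom_{\tS}(\GA,\tS)\cong\Hom_S(\GA,S).
\]
So $\GA\otimes_S\BC$ is self-injective.

Let $P'$ be any projective $A_\lambda$-module. The $\GA$-module $\Hom(P,P')$ is free over $S$ and has finite projective dimension. Its reduction therefore has finite projective dimension over $\GA\otimes_S\BC$, and so is projective. Hence $\Hom(P,P')$ is projective, and $P''=P\otimes_\GA\Hom(P,P')$ is a summand of a multiple of $P$. The evaluation $P''\to P'$ becomes bijective under $\Hom(P,-)$, and in particular under $\BV_\lambda$. By Proposition \ref{prop:V} it is an isomorphism.

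Thus $A_\lambda$ is Morita equivalent to $\GA$. This settles the regular blocks, including the derived equivalence.

Now let $\mu\in X\cap\overline\Ga$. By Proposition \ref{prop:translation}, $T_\lambda^\mu T_\mu^\lambda A_\mu\cong\tS\otimes_{S_\mu}A_\mu$. Hence $T_\lambda^\mu P$ is a projective generator for $A_\mu$. By \eqref{eq:onto} and flat base change, the opposite of its endomorphism ring is $S\otimes_{\BC[\CS_e]}\GA_{e,\mu}$. Reduction modulo the maximal ideal of $S$ gives the statement about $A_{x,\mu}$. This proves Theorem \ref{thm:1}.

\subsection{}
The augmentation ideal of $K_0(\CZ^\circ)\otimes\BQ$ is nilpotent. So rational powers of the class of a line bundle are defined in this ring by the binomial series.

\begin{lemma}\label{lem:class}
For every $\mu\in X$ we have $[\BE_\mu]=d\,[\CO(\mu)]^{-1/\ell}$ in $K_0(\CZ^\circ)\otimes\BQ$.
\end{lemma}
\begin{proof}
By \eqref{eq:E} the function $\varphi(\mu)=[\BE_\mu][\CO(\mu)]^{1/\ell}$ is $\ell X$-periodic, and $\varphi(0)=d$. Decomposing $\BE_\mu\otimes\St$ by Proposition \ref{prop:generic}, we obtain
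\begin{equation}\label{eq:mean}
(\dim\St)\,\varphi(\mu)=\sum_\nu\dim\St[\nu]\,[\CO(\nu)]^{-1/\ell}\varphi(\mu+\nu).
\end{equation}

For an integer $j$, the class $\sum_\nu\dim\St[\nu]\,[\CO(\nu)]^j$ comes from a $W_L$-invariant element of $\BZ[X]$, that is, from a virtual $L$-module. It is therefore equal to $\dim\St$. Being polynomial in $j$, it is equal to $\dim\St$ for all rational $j$. So constant functions satisfy \eqref{eq:mean}, and hence so does $\varphi-d$.

Suppose that $\varphi-d$ takes values in the $n$-th power of the augmentation ideal, where $n\geqq0$. Modulo the next power, \eqref{eq:mean} says that each value of $\varphi-d$ equals its average over $X/\ell X$. Thus $\varphi-d$ is constant modulo that power, and the constant is its value $0$ at the origin. By induction $\varphi=d$.
\end{proof}

We turn to Theorem \ref{thm:2}. Over $\Frac\tS$ the algebra $\hat A$ is the product of the algebras $\End(\BE_\mu)$ for $\mu\in X/\ell X$. By Lemma \ref{lem:class} its rank is $d^2\ell^{\rank X}$. For $A=U^\imath_\zeta$ we have $\rank X=\rank\Gk$, since $\theta$ is a semisimple element of $\sigma G$. Proposition \ref{prop:admissible} therefore gives
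\[
d=\ell^{(\dim\Gk-\rank\Gk)/2}.
\]

Let $M_b$ be the irreducible $A_\lambda$-module corresponding to $\CL_b$. The module $T_\mu^\lambda A_\mu$ is projective, with endomorphism ring $\tA_\mu^\op$. Hence the non-zero modules among
\[
T_\lambda^\mu M_b=\Hom(T_\mu^\lambda A_\mu,M_b)\qquad(b\in\mathbf B_e)
\]
are the irreducible $\tA_\mu$-modules, each occurring once. These are the same as the irreducible $A_{x,\mu}$-modules, because $\tS$ is local with residue field $\BC$. For $\mu\in\Ga$ none of them vanishes, since $A_\mu$ has $|\mathbf B_e|$ irreducible modules.

The projective module $T_\mu^\lambda A_\mu$ corresponds to a vector bundle $\CF$ on $\CV$ which extends $\CN_\mu$. Thus
\[
\dim T_\lambda^\mu M_b=\chi(\CL_b\otimes\CF^*),\qquad\CF^*|_{\CZ^\circ}\cong\BE_\mu.
\]

We claim that, for a vector bundle $\CF'$ on $\CV$, the number $\chi(\CL_b\otimes\CF')$ is an additive function of the class of $\CF'|_{\CZ^\circ}$. The scheme $\CV$ is flat over the power series ring $R$. Its generic fiber is $\CZ^\circ$, and its closed fiber $\CV_0$ is regular. Set the variables of $R$ equal to zero one at a time. Each step gives the specialization map, over a discrete valuation ring, between Grothendieck groups of coherent sheaves. The composite $K_0(\CZ^\circ)\to K_0(\CV_0)$ sends the class of $\CF'|_{\CZ^\circ}$ to that of $\CF'|_{\CV_0}$. The class of $\CL_b$ is a combination of classes of sheaves on $\CB_e\subset\CV_0$, so the claim follows.

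The claim and Lemma \ref{lem:class} give $\dim T_\lambda^\mu M_b=d\,h_b(-\mu/\ell)$. This proves Theorem \ref{thm:2}.

Finally, in the situation of Theorem \ref{thm:3} we can use the same $s$, $e$ and $a_0$ for both algebras. By Theorem \ref{thm:1} the algebras $A_x$ and $A'_{x'}$ are Morita equivalent, and by construction the equivalence preserves the labels $(\mu,b)$. By Theorem \ref{thm:2} the dimensions of corresponding irreducible modules are in the constant ratio $d/d'=\ell^{(\dim\Gk-\dim\Gk')/2}$. A finite-dimensional $\BC$-algebra is determined by its module category and the dimensions of its irreducible modules. Theorem \ref{thm:3} follows.

\begin{remark}{\rm
For $U'_\zeta(\mathfrak{so}_3)$ we have $d=\ell$, and $L$ is a torus, $SL_2$ or $SO_3$. If $\CB_e$ is a point, every irreducible $A_x$-module has dimension $\ell$. Otherwise $\CB_e=\mathbb P^1$, and the $\CL_b$ are $\CO_{\mathbb P^1}$ and $\CO_{\mathbb P^1}(-1)[1]$. Theorem \ref{thm:2} gives the dimensions $\ell-\langle\mu,\alpha^\vee\rangle$ and $\langle\mu,\alpha^\vee\rangle$. So $A_x$ then has exactly one irreducible module of each dimension $1,\dots,\ell$.}
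\end{remark}

\end{document}
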